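\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\car}{car}
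\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ddiv}{div}

\subjclass[2020]{14E05, 14J32, 14M25, 14E18}

\begin{document}

\title[Calabi--Yau varieties and piecewise isomorphisms]{Birational Calabi--Yau varieties which are not piecewise isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Birational Calabi--Yau varieties have the same class in the completed Grothendieck ring of varieties. We show that they need not be piecewise isomorphic. In every large dimension, we construct two birational smooth projective complex varieties with trivial canonical bundle, one of which has a subvariety that is birational to no subvariety of the other.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $X'$ be birational Calabi--Yau varieties. Here a \emph{Calabi--Yau variety} is a smooth connected projective complex variety with trivial canonical bundle. Batyrev \cite{Ba} proved that $X$ and $X'$ have the same Betti numbers. Kontsevich introduced motivic integration to show that they have the same class in the completion of $K_0(\Var_\CC)[\LL^{-1}]$, where $\LL$ is the class of the affine line (see \cite{DL}). His proof cuts the arc spaces of $X$ and $X'$ into infinitely many pieces which match. One may ask whether $X$ and $X'$ themselves can be cut into matching pieces.

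\begin{defn}
Two varieties $X$ and $X'$ are \emph{piecewise isomorphic} if there are finite partitions $X=\bigsqcup X_i$ and $X'=\bigsqcup X'_i$ into locally closed subvarieties with $X_i\cong X'_i$ for every $i$.
\end{defn}

Ivorra and Sebag \cite{IS} asked whether $K$-equivalent varieties, and in particular birational Calabi--Yau varieties, are piecewise isomorphic. They gave evidence for this and related it to conjectures on Chow motives. Equality in $K_0(\Var_\CC)$ does not imply piecewise isomorphism in general, by Borisov \cite{Bo}; see also Lin and Shinder \cite{LS}. Their examples, however, do not come from a birational map between Calabi--Yau varieties.

We prove that the answer is negative for Calabi--Yau varieties.

\begin{thm}\label{thm:main}
In every sufficiently large dimension, there exist birational Calabi--Yau varieties $X$ and $X'$ and an irreducible subvariety of $X'$ which is not birational to any subvariety of $X$. In particular, $X$ and $X'$ are not piecewise isomorphic.
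\end{thm}

The map $X\dashrightarrow X'$ is locally a toric flop. It replaces a family of tori over a base $B$, whose generic fiber is not rational, by a family whose generic fiber is rational. To rule out a second copy of the rational family elsewhere in $X$, we have to control rational subvarieties of a Calabi--Yau variety. We do this by placing the flop in a complete intersection of Fermat type, which we then twist by a large finite group.

\begin{rem}
The proof adapts several known ideas. Non-free stably free modules over quaternion groups go back to Swan \cite{Sw}. Section \ref{sec:torus} is an argument of Noether--Fano type, and Lemma \ref{lem:lc} is modeled on the use of vanishing theorems for theta divisors \cite{EL}. The concentric shells of Section \ref{sec:tri} are due to Knudsen, Mumford and Waterman \cite{KKMS}. They were extended to Cayley polytopes by Adiprasito, Liu and Temkin \cite{ALT}, and to dilation factors which are not highly divisible by Liu \cite{Liu}. We need a regular and equivariant version which keeps one simplex intact, so we give a full proof. Section \ref{sec:base} combines a construction of Auslander and Kuranishi \cite{AK}, the fixed point method for essential dimension \cite{RY}, and a degeneration argument in the manner of Gabber \cite[Appendix]{CT}.
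\end{rem}

\section{Preparatory reductions}

We reduce Theorem \ref{thm:main} to three propositions.

\begin{notation}
Let $d\ge2$ be a power of two and put $n:=4d$. Let $\Gamma$ be the generalized quaternion group of order $2n$ and let $z\in\Gamma$ be its unique involution. Put
\[
D:=\Gamma/\langle z\rangle,\qquad \Lambda:=\ZZ\Gamma/(1+z).
\]
Modules are left modules. Given a field $F$, a Galois extension of $F$ with group $\Gamma$, and a $\Gamma$-lattice $I$, we write $T_I$ for the $F$-torus with cocharacter lattice $I$.
\end{notation}

The lattice $\Lambda$ has rank $n$ and is induced from the sign character of $\langle z\rangle$. Hence $T_\Lambda$ is a Weil restriction of a one-dimensional torus, and is rational over $F$.

\begin{prop}\label{prop:torus}
If $d$ is large, then there is a $\Lambda$-module $I$ with $\Lambda\oplus I\cong\Lambda^2$ such that $T_I$ is not rational over $F$, for any $\Gamma$-extension of any field $F$ of characteristic zero.
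\end{prop}

Fix such $d$ and $I$. Let $N:=\ZZ\Gamma\oplus I$, a lattice of rank $r:=3n$, and let $T:=N\otimes\CC^\times$. Put $e:=(1,0)\in N$ and $s:=\sum_{g\in\Gamma}ge$. Let $\deg\colon N\to\ZZ$ be the augmentation on $\ZZ\Gamma$ and zero on $I$.

\begin{prop}\label{prop:toric}
There are an affine toric variety $S$ with torus $T$, defined by a $\Gamma$-stable cone of dimension $r$, and $\Gamma$-equivariant projective toric resolutions $Y\to S$ and $Y'\to S$ with the following properties.
\begin{enumerate}
\item The primitive generators of all rays of both fans have degree one.
\item Besides $T$, each of $Y$ and $Y'$ has exactly one $\Gamma$-stable orbit, say $O$ and $O'$. They are quotient tori of $T$ with cocharacter lattices $I$ and $\Lambda$ respectively. They lie over the fixed point of $S$, and the cocharacter $s$ acts trivially on them.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:base}
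Let $G=H\rtimes\Gamma$, where $H\cong(\ZZ/3)^m$ and $z$ acts nontrivially on $H$. There is an integer $\kappa>0$ such that for every $g\ge2$, there are a simple abelian variety $A$ of dimension $g$ and a free action of $G$ on the variety $\tilde B:=A^\kappa$ with the following properties.
\begin{enumerate}
\item No element of $G\setminus\{1\}$ acts as a translation.
\item Nonzero $H$-eigenfunctions in $\CC(\tilde B)$ whose characters are linearly independent over $\FF_3$ are algebraically independent over $\CC$.
\end{enumerate}
\end{prop}

Granting these, we construct $X$ and $X'$. The $\Gamma$-fixed vectors of $N_\RR$ are the multiples of $s$, so $s$ is interior to the cone of $S$. Thus $s$ defines a $\GG_m$-action on $S$, $Y$ and $Y'$, and a positive grading of $\CC[S]$. This action commutes with the finite group $T[3]\rtimes\Gamma$. Choose homogeneous invariants $\theta_1,\dots,\theta_r\in\CC[S]$ of this finite group, of a common degree $k$ divisible by $3$, which define a finite morphism $S\to\AA^r$. Put $m:=rk-2n-1>r$. For general $\lambda_{ij}\in\CC$, define
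\[
\Sigma:=\Bigl\{(y,u)\in Y\times(\AA^{m+1}\setminus0)\ \Big|\ \theta_i(y)=\sum_{j=0}^m\lambda_{ij}u_j^k\quad(1\le i\le r)\Bigr\}\Big/\GG_m,
\]
where $\GG_m$ acts on $u$ with weight one. Define $\Sigma'$ in the same way from $Y'$. Let $\Sigma^0\subset\PP^m$ be the common zero locus of the $r$ forms $\sum_j\lambda_{ij}u_j^k$. The orbits of $Y$ stratify $\Sigma$. The stratum of $T$ is quasi-finite over $\PP^m$, and the stratum of $O$ is $O\times\Sigma^0$.

For $U\subset\{r+1,\dots,m\}$, let $\PP_U\subset\PP^m$ be the coordinate subspace with coordinates $u_0,\dots,u_r$ and $u_j$, $j\in U$. Let $\Sigma_U\subset\Sigma$ be its preimage.

\begin{lem}\label{lem:Sigma}
The varieties $\Sigma$ and $\Sigma'$ are birational Calabi--Yau varieties of dimension $m$. The varieties $\Sigma_U$ and $\Sigma^0\cap\PP_U$ are smooth of pure dimensions $r+\sharp U$ and $\sharp U$, and none of their components is uniruled.
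\end{lem}

\begin{proof}
These varieties are projective. By Bertini's theorem, they and their strata are smooth of the expected dimensions. So every component of $\Sigma$ meets the stratum of $T$ and surjects onto $\PP^m$. The fiber over a point of $\Sigma^0$ is the central fiber of $Y\to S$, which is connected. Hence $\Sigma$ is connected. The same holds for $\Sigma'$, and the two share the stratum of $T$.

By Proposition \ref{prop:toric}(1), the invariant top form of $T$ multiplied by the character $\deg$ is a nowhere vanishing form on $Y$ and on $Y'$. Its $\GG_m$-weight is $\deg s=2n$. By adjunction, the canonical bundle of $\Sigma_U$ is the pullback of
\[
\cO(rk-2n-r-\sharp U-1)=\cO(m-r-\sharp U).
\]
It is nef, and it is trivial when $\Sigma_U=\Sigma$. Likewise $K_{\Sigma'}$ is trivial. The canonical bundle of $\Sigma^0\cap\PP_U$ is $\cO(rk-r-\sharp U-1)$, which is also nef.
\end{proof}

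Let $\mu_3^{m-r}$ act on the coordinates $u_{r+1},\dots,u_m$, and put
\[
H:=T[3]\times\mu_3^{m-r},\qquad G:=(T[3]\rtimes\Gamma)\times\mu_3^{m-r}=H\rtimes\Gamma.
\]
The group $G$ acts on $\Sigma$ and $\Sigma'$ compatibly with the birational map. Take $\tilde B$ as in Proposition \ref{prop:base} with $g>m+\kappa$. Then $G$ acts on the volume forms of $\Sigma\times\tilde B$ and $\Sigma'\times\tilde B$ through the same character $\chi$. It has values in $\mu_6$, since $\Gamma^{\mathrm{ab}}\cong(\ZZ/2)^2$. Let $G$ act through $\chi^{-1}$ on the elliptic curve with automorphism group $\mu_6$. Let $E$ be the product of this curve and an abelian variety of dimension less than $\kappa$ with trivial action. We define
\[
X:=(\Sigma\times E\times\tilde B)/G,\qquad X':=(\Sigma'\times E\times\tilde B)/G,\qquad B:=\tilde B/G.
\]
The actions are free, and the first two preserve the volume forms. So $X$ and $X'$ are birational Calabi--Yau varieties. Their dimension $m+\dim E+\kappa g$ can be any large integer.

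\begin{lem}\label{lem:constant}
Let $\psi\colon\tilde B\times\PP^n\dashrightarrow\Sigma$ be a rational map which is equivariant with respect to an automorphism of $G$, where $G$ acts trivially on $\PP^n$. Then its composite with $\Sigma\to\PP^m$ factors through $\tilde B$.
\end{lem}

\begin{proof}
The automorphism preserves $H$. Let $Z$ be the closure of the image of $\psi$. Restrict $\psi$ to $\tilde B\times\{t\}$ for general $t$. By Proposition \ref{prop:base}(2), nonzero $H$-eigenfunctions on $Z$ with independent characters are algebraically independent. Since $Z$ is irreducible and $\Gamma$-stable, its generic point lies in the stratum of $T$ or in that of $O$. Let $U$ be the set of $j>r$ such that $u_j$ does not vanish identically on $Z$.

Suppose first that the stratum is that of $T$. If $u_0,\dots,u_r$ all vanish on $Z$, then $\dim Z\le\sharp U-1$. Normalize $u_i=1$ for some $i\in U$. The other $u_j$, $j\in U$, and the $r$ coordinates of $y\in T$ are eigenfunctions with independent characters, which is impossible. So we may normalize $u_i=1$ for some $i\le r$. Now we get $r+\sharp U$ such eigenfunctions, and $Z$ is a component of $\Sigma_U$. It is not uniruled, so $\psi$ factors through $\tilde B$.

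Suppose next that the stratum is $O\times\Sigma^0$. Let $Z^0\subset\Sigma^0$ be the image of $Z$. If $u_0,\dots,u_r$ all vanish on $Z^0$, then the same reasoning shows that $Z^0$ is the whole coordinate space $\PP^{\sharp U-1}$. But this space is not contained in $\Sigma^0$. So some $u_i$ with $i\le r$ is nonzero, and we get $\dim Z^0\ge\sharp U$. Thus $Z^0$ is a component of $\Sigma^0\cap\PP_U$, and is not uniruled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that $B\times\PP^n$ is birational to a subvariety of $X'$ and to no subvariety of $X$.

A point $p\in\Sigma^0\cap\PP_\emptyset$ is fixed by $G$. Consider the subvariety
\[
(O'\times\{p\}\times\{0\}\times\tilde B)/G\subset X'.
\]
Its generic fiber over $B$ is a torsor under $T_\Lambda$ over the field $\CC(B)$. The torsor has a point over $\CC(\tilde B)^\Gamma$, because $\Gamma$ fixes the identity of $O'$. It has a point over $\CC(\tilde B)^H$, because the torus splits there. These extensions have coprime degrees, so the torsor is trivial. Hence the subvariety is birational to $B\times\PP^n$.

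Now suppose that $\varphi\colon B\times\PP^n\dashrightarrow X$ is birational onto its image. Since $B$ has no rational curves, the composite of $\varphi$ with $X\to B$ factors through a morphism $\gamma\colon B\to B$ \cite[Cor.~1.5]{KM}. The fibers of $X\to B$ have dimension $m+\dim E<g$, so $\gamma(B)$ has codimension less than $g$. On the other hand, $\gamma$ lifts to a morphism from a finite \'etale cover of $\tilde B$ to $\tilde B$. The image of this lift is a translate of an abelian subvariety of $A^\kappa$, and its codimension is divisible by $g$. So $\gamma$ is surjective and lifts to an invertible affine map of the universal cover. Conjugation by this map preserves translations and non-translations. By Proposition \ref{prop:base}(1), the translations in $\pi_1(B)$ are exactly the elements of $\pi_1(\tilde B)$. Therefore $\gamma$ induces an automorphism of $G$, and $\varphi$ lifts to a rational map
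\[
\tilde B\times\PP^n\dashrightarrow\Sigma\times E\times\tilde B
\]
which is equivariant with respect to it.

The induced map to $\PP^m\times E\times\tilde B$ factors through $\tilde B$ by Lemma \ref{lem:constant}. As $\varphi$ is generically finite, the generic point cannot go to the stratum of $T$. So the generic point $x$ of the image of $\varphi$ lies in the total space of the fibration
\[
(O\times\Sigma^0\times E\times\tilde B)/G\longrightarrow W:=(\Sigma^0\times E\times\tilde B)/G.
\]
Let $w\in W$ be its image and let $F$ be the residue field of $w$. Then
\[
F\subset\CC(B)\subset\CC(B)(t_1,\dots,t_n)=\CC(x),
\]
and the first extension is finite since $\gamma$ is surjective. The preimage of $w$ in $\Sigma^0\times E\times\tilde B$ is a single point, namely the image of the generic point of $\tilde B$. Its residue field is a $G$-extension of $F$. So the fiber over $w$ is a torsor under $T_I$ for a $\Gamma$-extension of $F$. For dimension reasons, $x$ is the generic point of this torsor. Thus $F$ is algebraically closed in $\CC(x)$, and $F=\CC(B)$. The torsor is then rational over $F$. It has an $F$-point, so $T_I$ is rational over $F$. This contradicts Proposition \ref{prop:torus}.
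\end{proof}

It remains to prove the three propositions. Proposition \ref{prop:torus} occupies the next two sections.

\section{The lattice}\label{sec:lattice}

We first find a stably free module with no short vectors.

\begin{lem}\label{lem:lattice}
If $d$ is large, then there is a $\Lambda$-module $I$ with $\Lambda\oplus I\cong\Lambda^2$ and the following property. Let $M$ be the dual lattice, let $\|\cdot\|$ be any $\Gamma$-invariant norm on $M_\RR$, and let $\|\cdot\|^*$ be the dual norm. Then
\[
\|\mu\|\,\|u\|^*>4\qquad(0\ne\mu\in M,\ 0\ne u\in I).
\]
\end{lem}

\begin{proof}
Let $K$ be the maximal real subfield of the $4d$-th cyclotomic field. It has degree $d$, discriminant $d_K=2^{d-1}d^d$, and one prime above $2$. The ring $\Lambda$ is an $\cO_K$-order in a totally definite quaternion algebra $\Lambda_\QQ$ over $K$. At each odd prime $\mathfrak p$, it is isomorphic to $M_2(\cO_{K,\mathfrak p})$.

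We use the following facts on locally principal $\Lambda$-ideals; see \cite{Fr}, \cite{SV} and \cite[\S\S49, 51]{CR}. Their stable isomorphism classes form the group
\[
K^\times_{>0}\backslash\hat K^\times/\nrd(\hat\Lambda^\times).
\]
All stable classes have the same mass, and each isomorphism class has mass at most one. By Eichler's formula, the total mass is at least $2(2\pi)^{-2d}d_K^{3/2}h_K$, where $h_K$ is the class number. Finally, a stably free ideal $I$ satisfies $\Lambda\oplus I\cong\Lambda^2$.

The group $\nrd(\hat\Lambda^\times)$ contains all units at odd primes and the squares of units at the prime above $2$. So there are at most $2^dh_K\cdot2^{d+1}$ stable classes. Hence the number of isomorphism classes of stably free ideals is at least
\begin{equation}\label{eq:many}
(4\pi)^{-2d}d^{3d/2}.
\end{equation}

Write $\Lambda_\RR=\prod_{i=1}^d\mathbb H$ and put $\langle x,y\rangle:=\frac1d\sum_i\operatorname{Re}(x_i\bar y_i)$. This form is $\Gamma$-invariant, and representatives of $D$ are an orthonormal basis of $\Lambda$. So $\Lambda$ is self-dual, and the dual $M$ of a locally principal ideal $I$ is again one. Put
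\[
\iota(I):=\min_{0\ne u\in I}[I:\Lambda u],\qquad R:=(64d)^d.
\]
If $\iota(I)\le R$ or $\iota(M)\le R$, then by duality $M$ or $I$ is isomorphic to an ideal $\mathfrak a\subset\Lambda$ of index at most $R$. Summing over the locally principal ideals $\mathfrak a\subset\Lambda$, we have
\[
\sum_{\mathfrak a}[\Lambda:\mathfrak a]^{-5/4}\le2\zeta_K(5/2)\zeta_K(3/2)\le2\cdot4^d.
\]
Indeed, the odd Euler factors count sublattices of $\cO_{K,\mathfrak p}^2$. The ring $\Lambda\otimes\ZZ_2$ is local with residue field $\FF_2$. So the generators of a principal ideal of index $q$ in it have Haar measure $1/(2q)$, and the factor at $2$ is at most $2$. It follows that at most $4^{d+1}(64d)^{5d/4}$ classes have $\iota(I)\le R$ or $\iota(M)\le R$. For large $d$, this is less than (\ref{eq:many}). Choose a stably free $I$ with $\iota(I)>R$ and $\iota(M)>R$.

The $d$ factors of $\Lambda_\RR$ are pairwise non-isomorphic irreducible real representations of $\Gamma$. So an invariant Euclidean norm and its dual have the form
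\[
\|\mu\|^2=\frac1d\sum a_i|\mu_i|^2,\qquad(\|u\|^*)^2=\frac1d\sum a_i^{-1}|u_i|^2.
\]
The covolume of $\Lambda u$ is $\prod|u_i|^4$, and the covolumes of $I$ and $M$ have product one. By the inequality of arithmetic and geometric means,
\[
\|\mu\|\,\|u\|^*\ge\bigl([M:\Lambda\mu][I:\Lambda u]\bigr)^{1/(4d)}>R^{1/(2d)}=4\sqrt n.
\]
For an arbitrary invariant norm, the John ellipsoid of the unit ball is invariant. Comparing with it loses a factor of at most $\sqrt n$.
\end{proof}

\section{The torus}\label{sec:torus}

We now show that the lattice of Lemma \ref{lem:lattice} satisfies Proposition \ref{prop:torus}. In the next lemma, the base field is algebraically closed of characteristic zero.

\begin{lem}\label{lem:lc}
Let $f$ be a Laurent polynomial with Newton polytope $P\subset M_\RR$ of dimension $n$. Let $Z$ be a smooth projective toric variety whose fan refines the normal fan of $P$, and let $\partial Z$ be its boundary. Let $D_f$ be the divisor of $f$ as a section of the line bundle $L_P$ given by $P$. If $c\in\QQ_{>0}$ satisfies $c(P-P)\cap M=\{0\}$, then $(Z,\partial Z+cD_f)$ is log canonical.
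\end{lem}

\begin{proof}
Take a large integer $k$ with $ck\in\ZZ$, and let $[k]\colon Z\to Z$ extend the $k$-th power map. Let $\cJ$ be the multiplier ideal of $c[k]^*D_f$. Fix a very ample toric divisor $L_0$. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Prop.~9.4.26]{La}, the sheaf
\[
\cJ\otimes\cO(K_Z+ckL_P+(n+1)L_0)
\]
is globally generated. Its sections are Laurent polynomials supported in $ckP+Q$, where $Q$ is a bounded set independent of $k$. For large $k$, the hypothesis implies that distinct lattice points of $ckP+Q$ are distinct modulo $kM$. Since $\cJ$ is invariant under the kernel of $[k]$, the space of sections is spanned by monomials. So $\cJ$ is invariant under the torus. But $[k]^*D_f$ contains no fixed point of the torus, and hence $\cJ=\cO_Z$.

We have $K_Z=[k]^*(K_Z+(1-1/k)\partial Z)$. By \cite[Prop.~5.20]{KM}, the pair $(Z,(1-1/k)\partial Z+cD_f)$ is klt. Let $k$ tend to infinity.
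\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
Suppose that $F(T_I)=F(t_1,\dots,t_n)$. Over the splitting field, write $t_i=f_i/f_0$ with Laurent polynomials $f_0,\dots,f_n$ having no common factor. They are unique up to a common unit. So the convex hull $P$ of their supports is $\Gamma$-stable up to translation. It has dimension $n$, since the $t_i$ are algebraically independent. As $z$ acts by $-1$, the polytope $P$ has a center $p\in\frac12M$, and $P-p$ is the unit ball of a $\Gamma$-invariant norm. Put
\[
c:=1\big/\min_{0\ne u\in I}\|u\|^*\in\QQ.
\]
By Lemma \ref{lem:lattice},
\begin{equation}\label{eq:short}
\|\mu\|>4c\qquad(0\ne\mu\in M).
\end{equation}
So Lemma \ref{lem:lc} applies with $2c$ in place of $c$.

Pass to an algebraic closure of $F$. Let $\omega$ be an invariant top form on the torus. We identify prime divisors of $\PP^n\supset\operatorname{Spec}\bar F[t_1,\dots,t_n]$ with their valuations $v$. The values of $v$ on characters define an element $u_v\in I$. Consider the $\QQ$-divisor
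\[
\Theta:=\ddiv(\omega)+c\sum_v\bigl(\langle p,u_v\rangle-\min_iv(f_i)\bigr)\,v
\]
on $\PP^n$. The sum is $\frac12\ddiv(\chi^{2p})-\ddiv(f_0)$ plus the hyperplane at infinity. Hence $\Theta$ has degree $c-(n+1)$.

We claim that $\Theta$ is effective. Fix $v$, and let $f$ be a general linear combination of the $f_i$. Then $f$ has Newton polytope $P$ and $v(f)=\min_iv(f_i)$. Moreover,
\[
v(D_f)=v(f)-\langle p,u_v\rangle+\|u_v\|^*.
\]
The integer $a:=\operatorname{ord}_v(\omega)+1$ is the log discrepancy of $v$ for $(Z,\partial Z)$. By Lemma \ref{lem:lc}, $a\ge2c\,v(D_f)\ge0$. The coefficient of $v$ in $\Theta$ is
\[
a-1+c\|u_v\|^*-c\,v(D_f)\ \ge\ a/2-1+c\|u_v\|^*.
\]
This is nonnegative if $u_v\ne0$ or $a\ge2$. Otherwise $v$ has its center on the torus and $a=1$, so $v$ is a prime divisor of the torus. Then $v(D_f)=0$, because the $f_i$ have no common factor, and the coefficient is zero. This proves the claim.

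Thus $c\ge n+1$. But $P-P$ contains a nonzero lattice vector, and its norm is at most $2$. This contradicts (\ref{eq:short}).
\end{proof}

\section{The triangulations}\label{sec:tri}

Next we prove Proposition \ref{prop:toric}. Let $\pi\colon N\to\ZZ D$ be the natural map on $\ZZ\Gamma$ and zero on $I$. Its kernel is
\[
J=\Lambda a\oplus I\cong\Lambda^2,\qquad a:=(1-z)e.
\]
Every nontrivial subgroup of $\Gamma$ contains $z$, so $\Gamma$ acts freely on $J_\RR\setminus0$.

The ring $\Lambda/2$ is local. So elementary matrices act transitively on the unimodular vectors of $J/2J$, and they lift to $J$. Hence $J$ has a $\Lambda$-basis whose first vector $a'$ is congruent to $a$ modulo $2J$. Put $e':=e+(a'-a)/2$. Then $\pi(e')=\pi(e)$ and $(1-z)e'=a'$. Therefore
\begin{equation}\label{eq:quot}
N/\ZZ\Gamma e\cong I,\qquad N/\ZZ\Gamma e'\cong J/\Lambda a'\cong\Lambda.
\end{equation}
Each of the orbits $\Gamma e$ and $\Gamma e'$ is part of a basis of $N$ and has sum $s$. We let $\sigma$ denote either of them. Our aim is to make $\sigma$ a simplex of a regular unimodular triangulation whose support does not depend on this choice.

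\begin{notation}
Let $V$ be the dual space of $J_\RR$. For $y\in N$, put $\bar y:=(y-zy)/2\in J_\RR$. A \emph{system} is a finite $\Gamma$-stable set $\cV\subset\pi^{-1}(D)$ spanning $N_\RR$, together with $\Gamma$-invariant real constants $c_y$, $y\in\cV$. We call $\pi(y)$ the \emph{color} of $y$. For $y\in\cV$ and $i\in D$, define functions on $V$ by
\[
\ell_y(x):=\langle\bar y,x\rangle+c_y,\qquad\phi_i:=\max_{\pi(y)=i}\ell_y,\qquad\Delta_y:=\phi_{\pi(y)}-\ell_y\ge0.
\]
We say that $y$ is \emph{active} at $x$ if $\Delta_y(x)=0$. Points which are nowhere active are discarded. A \emph{simplex} is a set of points which are active at a common $x$. Let $P_i$ be the convex hull of the points of color $i$. For a simplex $\rho$, the group $L(\rho):=\ZZ\rho\cap J$ is generated by the differences of points of $\rho$ of equal color. We call $\rho$ \emph{unimodular} if $L(\rho)$ is saturated in $J$.
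\end{notation}

\begin{defn}
A system is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(G1)] Every simplex is linearly independent in $N$.
\item[(G2)] The set of points active at $0$ is $\sigma$.
\item[(G3)] If $\alpha$ and $\beta$ are non-unimodular simplices and $\alpha\cup\beta$ is a simplex, then $\alpha\cup g\beta$ is not a simplex for any $g\in\Gamma\setminus\{1\}$.
\end{enumerate}
\end{defn}

The simplices of a good system form the regular triangulation, with heights $-c_y$, of the cone spanned by the $P_i$. A maximal simplex $\tau$ has $r$ elements, and we put
\[
\ind\tau:=[N:\ZZ\tau]=[J:L(\tau)].
\]
Each $\phi_i$ is even and convex. If $y$ and $zy$ are active at $x$, then $\ell_y(0)=\phi_{\pi(y)}(x)\ge\phi_{\pi(y)}(0)$. So (G2) alone implies:
\begin{equation}\label{eq:pair}
\text{if $y$ and $zy$ lie in a common simplex, then $y\in\sigma$.}
\end{equation}

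\begin{lem}\label{lem:start}
There are good systems for $\sigma=\Gamma e$ and for $\sigma=\Gamma e'$ with the same polytopes $P_i$.
\end{lem}

\begin{proof}
Identify $V$ with $J_\RR$ by an invariant inner product. Let $R_0$ be the covering radius of $J$. For large $R$, put
\[
\cY:=\{y\in\pi^{-1}(D)\mid R-R_0\le|\bar y|\le R+R_0\},\qquad\cV:=\sigma\cup\cY.
\]
The polytopes $P_i$ depend only on $\cY$. Take $c_y=1$ on $\sigma$, and generic invariant constants $c_y\in[0,1/R]$ on $\cY$. Then (G2) holds.

Suppose that $y\in\cY$ is active at $x$. Since $\phi_i\ge1$, we have $|x|\ge1/(3R)$. Comparing $y$ with a point of the same color near $Rx/|x|$, we get $\langle\bar y,x\rangle\ge(R-R_0-3)|x|$. So the angle between $\bar y$ and $x$ is uniformly small for large $R$. Now $\Gamma$ acts freely on the unit sphere. Therefore, if $y,y'\in\cY$ lie in a common simplex, then $y$ and $gy'$ do not for $g\ne1$. This gives (G3), since every non-unimodular simplex meets $\cY$.

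Finally, a nontrivial relation $\sum\lambda_yy=0$ on a simplex implies $\sum\lambda_yc_y=0$. It involves a point of $\cY$, and the orbit of this point meets the simplex only once. So generic constants exclude it, and (G1) holds.
\end{proof}

A \emph{box point} is an element $w=\sum_{v\in\alpha}w_vv\in N$, where $\alpha$ is a nonempty simplex and $0<w_v<1$. We call $\alpha$ its \emph{support}. It is not unimodular. Put $h:=2\cdot r!$. The following lemma lowers indices near a chosen set of box points.

\begin{lem}\label{lem:step}
Let a good system be given, with a $\Gamma$-stable set $\cW$ of box points. Assume that no simplex contains the supports of two distinct elements of $\cW$. Then there is a good system with polytopes
\[
P_j+h\sum_{i\in D}P_i-\frac h2s\qquad(j\in D),
\]
together with the following $\Gamma$-equivariant data. Each new point $y$ is declared \emph{plain} or \emph{special}, and has a \emph{carrier} $\car y$, which is an old simplex. Writing $\car\rho:=\bigcup_{y\in\rho}\car y$ for a new simplex $\rho$, we have:
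\begin{enumerate}
\item The set $\car\rho$ is an old simplex. If $\rho$ has a special point, then $\car\rho$ contains the support of an element of $\cW$.
\item If all points of $\rho$ are plain, then $L(\rho)$ is a saturated subgroup of $L(\car\rho)$.
\item If $\rho$ is maximal, then so is $\car\rho$, and $\ind\rho\le\ind\car\rho$. The inequality is strict if $\car\rho$ contains the support of an element of $\cW$.
\end{enumerate}
\end{lem}

\begin{proof}
There is $\eta>0$ such that $\{y\mid\Delta_y(x)\le\eta\}$ is a simplex for every $x$. Indeed, if $\rho$ is not a simplex, then $\max_{y\in\rho}\Delta_y$ is positive and piecewise affine, so it has a positive minimum. We choose successively
\[
\eta\gg\delta\gg\epsilon\gg\epsilon'\gg\epsilon''>0,
\]
each small relative to all earlier choices. A \emph{copy} of $\phi_i$ is a function $\max_{\pi(y)=i}(\ell_y+p_y)$ with $|p_y|\le\epsilon''$. Each occurrence of a copy below has its own perturbations $p_y$.

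\smallskip
\emph{Step 1: the new functions.} For $j\in D$, we define $\phi_j^{\mathrm{new}}$ as the maximum of several functions, which we call its \emph{terms}. Put $m_{ji}:=h$ for $i\ne j$ and $m_{jj}:=h+1$. The first term is
\[
\Phi_{j,0}:=\phi_j+\sum_i(\text{$h$ copies of $\phi_i$}).
\]
Here $\phi_j$ counts as an unperturbed copy, and the other copies come in pairs exchanged by $z$.

The remaining terms are attached to the elements $w\in\cW$. By (G3), $\Gamma$ acts freely on $\cW$. So we make the choices for one $w$ in each orbit and transport them. Let $\alpha$ be the support of $w$, and write $\pi(w)=\sum b_i\,i$. The $b_i$ are integers, so each color occurring in $\alpha$ occurs at least twice. Choose $i_0$ such that $b:=b_{i_0}$ is maximal, and choose $v_0\in\alpha$ of color $i_0$. Put $w_0:=w_{v_0}$ and $l:=h/b$, an integer which is at least two. Put also
\[
\ell_w:=\sum_{v\in\alpha}w_v\ell_v,\qquad\Delta_w:=\sum_{v\in\alpha}w_v\Delta_v=\sum_ib_i\phi_i-\ell_w.
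\]
Choose pairwise distinct numbers $\delta_{j,k}\in[\delta,2\delta]$, decreasing in $k$. We add the terms
\[
\Phi_{j,k}:=\delta_{j,1}+\dots+\delta_{j,k}+k\ell_w+\sum_i(\text{$m_{ji}-kb_i$ copies of $\phi_i$}),
\]
where $1\le k\le l$ if $j\ne i_0$, and $1\le k\le l-1$ if $j=i_0$. Note that for $j\ne i_0$, the last term $\Phi_{j,l}$ has no copy of $\phi_{i_0}$.

The term $\Phi:=\Phi_{i_0,l-1}$ has $b+1$ copies of $\phi_{i_0}$. We modify it by lowering $\ell_{v_0}$ by $\epsilon$ in $b$ of them. Let $f$ be the maximum of the $\ell_y$ with $\pi(y)=i_0$ and $y\ne v_0$. Put $t:=\delta_{i_0,1}+\dots+\delta_{i_0,l-1}+\epsilon'$. For $j=i_0$, we add two more terms:
\begin{align*}
\Phi'&:=t+l\ell_w+(\text{a copy of $f$})+\sum_{i\ne i_0}(\text{$h-lb_i$ copies of $\phi_i$}),\\
\Phi''&:=t-w_0\epsilon+l\ell_w+\ell_{v_0}+\sum_{i\ne i_0}(\text{$h-lb_i$ copies of $\phi_i$}).
\end{align*}
The group $\Gamma$ permutes the perturbed copies freely. We take the perturbations generic subject to equivariance.

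Expanding the sums, we write $\phi_j^{\mathrm{new}}$ as a maximum of affine functions. Each of them belongs to a sum of old points and a multiple of some $w$. After subtracting $(h/2)s$, this sum is a point of color $j$. Since $\bar s=0$, we obtain a system. Its polytopes are as stated, because $w\in\sum b_iP_i$. A point is plain if it comes from some $\Phi_{j,0}$, and special otherwise. Its carrier consists of the old points in the sum, together with $\alpha$ if $w$ occurs. Step 3 will show that an active point arises from only one such sum.

At $x=0$, we have $\Delta_w>0$ for all $w$, so only the terms $\Phi_{j,0}$ attain the maxima. Each pair of copies contributes $y+zy$ with $y\in\sigma$, and these contributions add up to $(h/2)s$. Hence (G2) holds.

\smallskip
\emph{Step 2: ties inside the copies.} Fix $x\in V$. A term is \emph{active} if it attains the maximum $\phi_j^{\mathrm{new}}(x)$. For each copy $C$ in an active term, let $S_C$ be the set of old points attaining the maximum in $C$. These points have $\Delta_y(x)=O(\epsilon)$. We have
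\begin{equation}\label{eq:shell}
\Phi_{j,k}-\Phi_{j,k-1}=\delta_{j,k}-\Delta_w+O(\epsilon).
\end{equation}
Put $u:=\ell_{v_0}-f$ and
\[
\Delta':=\sum_{v\in\alpha,\ \pi(v)\ne i_0}w_v\Delta_v+\sum_{v\in\alpha\setminus\{v_0\},\ \pi(v)=i_0}w_v(f-\ell_v)\ge0.
\]
Then $\ell_w=\sum_{i\ne i_0}b_i\phi_i+bf+w_0u-\Delta'$. With $u^+:=\max(u,0)$, we obtain
\begin{equation}\label{eq:tip}
\begin{aligned}
\Phi-\Phi'&=\Delta'+(u^+-w_0u)+b(u-\epsilon)^+-\epsilon'+O(\epsilon''),\\
\Phi-\Phi''&=\Delta'+(-u)^++\bigl(b(u-\epsilon)^+-w_0(u-\epsilon)\bigr)-\epsilon'+O(\epsilon'').
\end{aligned}
\end{equation}
So $\Phi'$ is active only if $\Delta'$ and $u$ are $O(\epsilon')$, and $\Phi''$ is active only if $\Delta'$ and $u-\epsilon$ are $O(\epsilon')$. In both cases $\Delta_w=O(\epsilon)$. In the first case $f=\phi_{i_0}+O(\epsilon)$, so the above bound on $\Delta_y$ holds also for the copy of $f$.

Let $\tau$ be a maximal old simplex containing all $y$ with $\Delta_y(x)\le\eta$. It contains every $S_C$. If a term attached to $w$ is active, then $\Delta_w\le3\delta$ and $\alpha\subset\tau$. So this happens for at most one $w$.

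Join each copy $C$ in an active term to the points of $S_C$. We claim that this bipartite graph is a forest. A cycle lies in one color, and forces an alternating sum of perturbations to be a multiple of $\epsilon$. It contains a perturbed copy $C$, say with neighbors $y$ and $y'$, since each color has only one unperturbed copy. Within one color, equivariance only identifies the perturbation of $y$ in $C$ with that of $zy$ in $zC$. By (\ref{eq:pair}), the perturbations of $C$ can therefore cancel only if $y,y'\in\sigma$ and the cycle is $C,y,zC,zy$. In that case the alternating sum is $\pm2(p_y-p_{zy})$. So the condition is never trivial, and genericity proves the claim.

It follows that the groups $L(S_C)$ are linearly independent, and that their sum $L_0$ is saturated in $L(\tau)$.

\smallskip
\emph{Step 3: ties between terms.} Let $\xi_v$, $v\in\tau$, be the coordinates on $N_\RR$ for the basis $\tau$. We claim that one of the following holds.
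\begin{enumerate}
\item[(i)] For each $j$, exactly one term is active.
\item[(ii)] For one $j$ exactly two terms are active, and for every other $j$ exactly one is. There is $v\in\alpha$ such that $\xi_v$ vanishes on $L_0$, and its values on the active points of the two terms differ by a number $\beta\in(0,1)$.
\end{enumerate}
Suppose that two terms $\Phi_{j,k}$ with the same $j$ are active. By (\ref{eq:shell}), they are consecutive and $\Delta_w=\delta_{j,k}+O(\epsilon)$ for some $k$. There is no other tie, as the $\delta_{j,k}$ are distinct. Some $v\in\alpha$ has $\Delta_v\ge\delta/(2r)$, so it lies in no $S_C$. Thus (ii) holds with $\beta=w_v$.

The only other possible tie is between $\Phi$ and one of $\Phi'$ and $\Phi''$. Then $\Delta_w=O(\epsilon)$. So for $j\ne i_0$ the active term is $\Phi_{j,l}$, which has no copy of $\phi_{i_0}$. If $\Delta'\ge\epsilon'/3$, then some $v\in\alpha\setminus\{v_0\}$ lies in no $S_C$, and (ii) holds with $\beta=w_v$. Otherwise (\ref{eq:tip}) shows that $u$ is at distance at least $\epsilon'/(3b)$ from $0$ and from $\epsilon$. There are three cases.
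\begin{itemize}
\item If $u<0$, then the tie is with $\Phi'$, and $v_0$ lies in no $S_C$. Take $v=v_0$ and $\beta=w_0$.
\item If $0<u<\epsilon$, then the unlowered copy of $\phi_{i_0}$ in $\Phi$ has $S_C=\{v_0\}$, and no other $S_C$ contains $v_0$. The values of $\xi_{v_0}$ on $\Phi$, $\Phi'$ and $\Phi''$ are $(l-1)w_0+1$, $lw_0$ and $lw_0+1$. Take $v=v_0$, with $\beta=1-w_0$ or $\beta=w_0$.
\item If $u>\epsilon$, then the tie is with $\Phi''$, and every copy of $\phi_{i_0}$ in $\Phi$ has $S_C=\{v_0\}$. Take another $v\in\alpha$ of color $i_0$, and $\beta=w_v$.
\end{itemize}
This proves the claim.

Let $Q_j$ be the set of new points of color $j$ which are active at $x$. By the two claims, $Q_j$ is the vertex set of a product of simplices or of a join of two such products, and distinct active sums give distinct points. The groups generated by the differences in the various $Q_j$ are linearly independent. Let $L_1$ be their sum. In case (i), $L_1=L_0$. In case (ii), $L_1=L_0\oplus\ZZ\theta$ with $\xi_v(\theta)=\beta$.

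Suppose that $L_1$ has finite index in $J$. In case (ii), $L_0$ is the kernel of the surjection $\xi_v\colon L(\tau)\to\ZZ$. Hence
\begin{equation}\label{eq:drop}
[J:L_1]=\beta\ind\tau<\ind\tau.
\end{equation}
In case (i), $L_1=L(\tau)$, and we claim that $\tau$ contains the support $\alpha$ of no $w\in\cW$. Otherwise each $v\in\alpha$ lies in some $S_C$ with $\sharp S_C\ge2$, because $L_0$ has full rank. Then $\Delta_w=O(\epsilon)$, so the active terms for $j\ne i_0$ have no copy of $\phi_{i_0}$. The tie involving $v_0$ must then occur in $\Phi$. So $\Phi$ is active, $\Delta'=O(\epsilon'')$, and one of $u$ and $u-\epsilon$ is $O(\epsilon'')$. By (\ref{eq:tip}), $\Phi'$ or $\Phi''$ exceeds $\Phi$, a contradiction.

\smallskip
\emph{Step 4: triangulating the cells.} Raise the constants of the $\Gamma$-orbits of new points other than $\sigma$, one after another, by small and rapidly decreasing amounts. This refines the subdivision and preserves (G2). By (\ref{eq:pair}), each of these orbits meets each $Q_j$ at most once. Also $\sigma$ is linearly independent. So $Q_j$ receives a pulling triangulation. The polytope spanned by $Q_j$ has width one with respect to each facet, in the affine lattice generated by $Q_j$. All pulling triangulations of such a polytope are unimodular in that lattice \cite[\S2.1]{HPPS}.

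Hence (G1) holds, and each new simplex $\rho$ has $L(\rho)$ saturated in the group $L_1$ of some $x$. We have $\car\rho\subset\tau$, which gives (1). If $\rho$ has only plain points, then $L(\rho)$ is saturated in $L_0$ and so in $L(\tau)$. This gives (2). If $\rho$ is maximal, then $L(\rho)=L_1$ and $\car\rho=\tau$. So (3) follows from (\ref{eq:drop}) and the last claim of Step 3. By (1) and (2), the carrier of a non-unimodular simplex is non-unimodular. Therefore (G3) is inherited from the old system.
\end{proof}

\begin{lem}\label{lem:end}
Finitely many applications of Lemma \ref{lem:step} turn any good system into one whose maximal simplices all have index one.
\end{lem}

\begin{proof}
Let $q>1$ be the largest index in the given system. It suffices to make all indices less than $q$. Call the points of the given system \emph{standard}. After each step, call a point standard if it is plain and its carrier consists of standard points. A simplex is standard if all its points are. Let $\car_0$ denote the iterated carrier in the given system. By Lemma \ref{lem:step}, at every stage:
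\begin{itemize}
\item a standard simplex $\rho$ has $L(\rho)$ saturated in $L(\car_0\rho)$;
\item all indices are at most $q$, and a maximal simplex which is not standard has index less than $q$.
\end{itemize}

Fix a maximal simplex $\tau_0$ of index $q$ in the given system, and fix $y_0\in J\setminus L(\tau_0)$. At the current stage, consider the standard maximal simplices $\tau$ with $\car_0\tau=\tau_0$. They satisfy $L(\tau)=L(\tau_0)$. So each has a unique box point, supported in $\tau$, which is congruent to $y_0$ modulo $\ZZ\tau$. Let $\cW$ be the union of the $\Gamma$-orbits of these box points.

We check the assumption of Lemma \ref{lem:step}. Let $w$ and $w'$ be two of these box points, with supports $\alpha$ and $\alpha'$, and suppose that $\alpha\cup g\alpha'$ is a simplex. Both $\car_0\alpha$ and $\car_0\alpha'$ are non-unimodular subsets of $\tau_0$. So $g=1$ by (G3). Now $\rho:=\alpha\cup\alpha'$ is a standard simplex, and $L(\rho)$ is saturated in $L(\tau_0)$. Choose $y\in\ZZ\alpha$ and $y'\in\ZZ\alpha'$ such that $w-y$ and $w'-y'$ lie in $J$. Both are congruent to $y_0$ modulo $L(\tau_0)$. Their difference lies in $L(\tau_0)\cap\RR\rho=L(\rho)$. So $w-w'\in\ZZ\rho$, and $w=w'$.

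Apply Lemma \ref{lem:step}. A standard maximal simplex with $\car_0$ in the orbit of $\tau_0$ would have index $q$. By assertion (3) of that lemma, no such simplex remains, and none appears in later steps. We repeat this for each of the finitely many $\tau_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:toric}]
Apply Lemma \ref{lem:end} to the two systems of Lemma \ref{lem:start}. By adding steps with $\cW=\emptyset$, we may use the same number of steps for both. The resulting systems have the same polytopes, so they triangulate the same cone. Let $S$ be the toric variety of this cone, and let $Y$ and $Y'$ be given by the triangulations for $\Gamma e$ and $\Gamma e'$. They are smooth, projective over $S$ and $\Gamma$-equivariant, and (1) holds.

A nonzero $\Gamma$-stable cone contains a multiple of $s$ in its relative interior. So it is the cone spanned by $\sigma$. Assertion (2) follows from (\ref{eq:quot}) and the fact that $s$ is interior to the cone of $S$.
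\end{proof}

\section{The base}\label{sec:base}

Finally we construct the abelian variety $\tilde B$.

\begin{proof}[Proof of Proposition \ref{prop:base}]
Take a complex curve of genus $g$ which is generic over $\bar\QQ$. Its Jacobian $A$ is simple \cite[\S11.5]{BL}. The curve specializes to an irreducible rational curve with $g$ nodes, along a valuation ring $\mathfrak o$ of $\CC$ with residue field $k_0$ of characteristic zero. So $A$ extends to a smooth group scheme over $\mathfrak o$ whose special fiber is a split torus. Since $\mathfrak o$ is henselian, a point of order three of this torus lifts to a point $a_3\in A$ of order three. Let $a_2\in A$ be any point of order two.

For a subgroup $G'\subset G$ and an injective homomorphism $\lambda\colon G'\to A^t$, consider the variety
\[
\{f\colon G\to A^t\mid f(g'g_0)=f(g_0)+\lambda(g')\text{ for }g'\in G',\ g_0\in G\}\cong A^{t[G:G']}.
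\]
The group $G$ acts on it by right translation of the argument. No nontrivial element of a conjugate of $G'$ has a fixed point. The linear part of the action permutes the factors as $G$ permutes the cosets of $G'$.

Let $B_1$ be this variety for an isomorphism $H\cong\langle a_3\rangle^m\subset A^m$. Let $B_2$ be this variety for $\langle z\rangle\cong\langle a_2\rangle\subset A$. Put $\tilde B:=B_1\times B_2$. It is a power of $A$ with exponent independent of $g$. An element of prime order in $G$ lies in $H$ or is conjugate to $z$, so the action is free. Since $\langle z\rangle$ is not normal, $G$ permutes its cosets faithfully. This proves (1).

For (2), we construct an $H$-invariant valuation $\nu$ of $\CC(\tilde B)$ such that $H$ acts trivially on the residue field. It is the composite of three valuations.

The group $H$ fixes a point of $B_2$, given by a function $f$ which is constant on the cosets of $H$. Choose local parameters at this point which are $H$-eigenfunctions. They define a lexicographic valuation of $\CC(\tilde B)$ with residue field $\CC(B_1)$.

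Next, $H$ acts on $B_1$ by translations with coordinates in $\langle a_3\rangle$. This action extends to the model of $B_1$ over $\mathfrak o$. The local ring at the generic point of the special fiber is a valuation ring. Its residue field is the function field of a torus over $k_0$, on which $H$ acts by translations.

The third valuation is a lexicographic monomial valuation of this last field. Its residue field is $k_0$.

Let $f_1,\dots,f_t$ be nonzero eigenfunctions with independent characters. Suppose that $\sum n_i\nu(f_i)\in\nu(\CC^\times)$ for some integers $n_i$ which are not all zero. Since $\nu(\CC^\times)$ is divisible, we may assume that the $n_i$ have no common factor. A constant multiple of $\prod f_i^{n_i}$ is then a $\nu$-unit on which $H$ acts by a nontrivial character. This is impossible, because $H$ acts trivially on the residue field. Thus distinct monomials in the $f_i$ have distinct values modulo $\nu(\CC^\times)$, and they are linearly independent over $\CC$.
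\end{proof}

This finishes the proofs of the three propositions, and so of Theorem \ref{thm:main}.

\section{Closing comments}

Our varieties have a finite \'etale cover with an abelian factor. The proof uses this cover to make maps from $B\times\PP^n$ equivariant. We do not know a simply connected example. The dimension is also enormous, because Lemma \ref{lem:lattice} rests on counting, and we have not tried to lower it.

We do not know whether $[X]=[X']$ in $K_0(\Var_\CC)$. If this equality holds, then Theorem \ref{thm:main} shows that it cannot be obtained by cutting $X$ and $X'$ alone.

The two sequences $0\to\ZZ\Gamma\to N\to I\to0$ and $0\to\ZZ\Gamma\to N\to\Lambda\to0$ given by (\ref{eq:quot}) show that $T_I$ is stably birational to $T_\Lambda$. So the two families of tori exchanged by the flop cannot be told apart by stable birational invariants. It also means that Proposition \ref{prop:torus} is incompatible with Voskresenski\u{\i}'s conjecture that stably rational tori are rational (see \cite[Rem.~2.10]{FHY}).

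\end{document}
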